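\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[utf8]{inputenc}

\title[The interior of the bifurcation locus]{The interior of the bifurcation locus for holomorphic mappings on $\mathbb{P}^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\pk}{\mathbb{P}^k}
\newcommand{\hd}{\mathcal{H}_d}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\inv}{^{-1}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} #2\par}
\DeclareMathOperator{\bif}{Bif}
\DeclareMathOperator{\crit}{Crit}
\DeclareMathOperator{\pc}{PC}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
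\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Dujardin proved that the bifurcation locus in the space of degree $d$ endomorphisms of $\pk$ has non-empty interior when $k,d\geq 2$. We show that every Latt\`es map, in any degree and any dimension $k\geq 2$, is a Lebesgue density point of this interior. This proves a conjecture of Dujardin in a strong form. We also answer a question of his by showing that, for all $k,d\geq 2$, the bifurcation locus is not the closure of its interior.
\end{abstract}

\maketitle

\section{Introduction}

Let $\hd=\hd(\pk)$ be the space of holomorphic endomorphisms of $\pk$ of degree $d\geq 2$. For $k=1$, stable maps are dense in $\hd$, by the work of Ma\~n\'e, Sad and Sullivan \cite{mss} and Lyubich \cite{lyubich}. For $k\geq 2$, Berteloot, Bianchi and Dupont \cite{bbd} built a stability theory on the support $J^*$ of the measure of maximal entropy. We denote by $\bif\subset\hd$ the corresponding bifurcation locus. Dujardin \cite{dujardin} discovered that $\bif$ has non-empty interior for all $k,d\geq 2$ (see also \cite{bt} for a special family).

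\medskip

The paper \cite{dujardin} ends with three problems about the size of this interior. The first one, on products of polynomials, was solved by Taflin \cite{taflin}. The second is the conjecture that the interior of $\bif$ accumulates on every Latt\`es map of $\mathbb{P}^2$. Berteloot and Bianchi \cite{bb} showed that $\bif$ has full Hausdorff dimension near such maps. Biebler \cite{biebler} proved the conjecture when the degree exceeds a non-explicit bound depending on the underlying torus, and to our knowledge this is the best result so far. The third problem asks whether $\bif$ is the closure of its interior. More recent works \cite{ab,gtv,gt} produce open sets of bifurcations of maximal order, by constructions based on skew products.

In this paper we settle the second and third problems. Using a chart, we write the maps close to $f\in\hd$ as $f+v$, with $v\in T_f\hd$.

\begin{mainthm}
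Let $k\geq 2$ and $d\geq 2$, and let $f\in\hd(\pk)$ be a Latt\`es map. There is a finite union $\mathcal Z$ of complex hyperplanes of $T_f\hd$ such that every $v\notin\mathcal Z$ has a neighborhood $\mathcal O$ for which, for some $s_0>0$,
$$f+sv'\in\bif\quad\text{ whenever } v'\in\mathcal O\text{ and }0<s<s_0 .$$
In particular $f$ is a Lebesgue density point of the interior of $\bif$. Moreover, for a generic projective vector field $X$, the map $\exp(tX)\circ f$ lies in the interior of $\bif$ for every small $t\in\cc^*$.
\end{mainthm}

Latt\`es maps exist in every degree and dimension (take symmetric products of one-dimensional examples), so this contains the main theorem of \cite{dujardin}. In the opposite direction we prove the following.

\begin{thm}\label{thm:thin}
For every $k\geq 2$ and $d\geq 2$ there is an open set $U\subset\hd(\pk)$ such that $\bif\cap\, U$ is non-empty and nowhere dense.
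\end{thm}

As in \cite{dujardin}, we obtain robust bifurcations by making the post-critical set intersect a blender, in the sense of Bonatti and D\'iaz \cite{bd}. A Latt\`es map is conformal in flat coordinates, so there is no invariant cone field, and after perturbation the direction of a hypersurface drifts under iteration. We borrow from Biebler the plan of correcting this drift by a suitable choice of inverse branches, and of looking for a well-oriented piece of the post-critical set. In \cite{biebler} both are produced by interpolation, which requires a large degree.

Our mechanism is that in flat coordinates the first variation of $f$ has \emph{poles}, along the ramification locus of the uniformizing map. An orbit passing near a pole undergoes a very large drift, whose direction we can choose. Where two polar hyperplanes cross, the perturbation bends the post-critical set. Both effects occur for a generic perturbation, whatever the degree.

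Theorem \ref{thm:thin} is more elementary. We construct maps for which $J^*$ is so thin that it contains at most one critical point, and the one-dimensional argument for the density of stability can then be adapted. The guiding picture is the center manifold theorem of Bonatti and Crovisier \cite{bc}, although we do not use it.

\medskip

After some preliminaries in \S\ref{sec:prel}, we show in \S\ref{sec:poles} that the poles do not cancel. Curved pieces of the post-critical set are constructed in \S\ref{sec:curved}. The blender is built in \S\ref{sec:blender}, where the Main Theorem is proved. Theorem \ref{thm:thin} is established in \S\ref{sec:thin}, which only relies on \S\ref{subs:stability}. Two remaining questions are stated in \S\ref{sec:further}.

\section{Preliminaries}\label{sec:prel}

{\bf Notation:} we put $\pc(g)=\bigcup_{n\geq 1}g^n(\crit(g))$. The linear part of an affine map $T$ is $\vec T$, and the direction of an affine subspace $H$ is $\vec H$. The letters $c$ and $C$ denote positive constants.

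\subsection{Stability and Misiurewicz parameters}\label{subs:stability}
The set $J^*(g)$ is totally invariant, varies lower semicontinuously with $g$, and is accumulated by the preimages of a generic point (see \cite{ds}). A map $g_0$ is a \emph{Misiurewicz parameter} if there are $n\geq1$ and a repelling periodic point $p(g)\in J^*(g)$, holomorphic in $g$ near $g_0$, such that the relation $p(g)\in g^n(\crit(g))$ holds at $g_0$ but not identically.

\begin{thm}[Berteloot, Bianchi \& Dupont {\cite[Theorem 1.1]{bbd}}]\label{thm:bbd}
The bifurcation locus is the closure of the set of Misiurewicz parameters.
\end{thm}

We will apply it through the following variant of the criterion in \cite[\S2.2]{dujardin}.

\begin{lem}\label{lem:criterion}
Let $U\subset\hd$ be open and connected, and let $B\subset\pk$ be biholomorphic to a bounded convex domain of $\cc^k$. Let $h_{i,g}:B\to B$ be finitely many inverse branches of iterates of $g$, holomorphic in $g\in U$, with images in a fixed compact subset of $B$. Assume that $B$ meets $J^*(g)$ for all $g\in U$, and that $B\cap\pc(f)=\emptyset$ for some $f\in U$. If the limit set of the $h_{i,g_0}$ meets $\pc(g_0)$, then $g_0\in\bif$.
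\end{lem}

\begin{proof}
The branches uniformly contract the Kobayashi metric. Hence the point $a(g)$ of the limit set with itinerary $(i_1,i_2,\dots)$ is the uniform limit of the fixed points $p_j(g)$ of $h_{i_1,g}\circ\dots\circ h_{i_j,g}$. These are repelling periodic points, holomorphic in $g$. They lie in $J^*(g)$, being limits of preimages of a point of $B\cap J^*(g)$. Suppose that $a(g_0)\in g_0^n(\crit(g_0))$. The hypersurface $\bigcup_g\{g\}\times g^n(\crit(g))$ does not contain the graph of $a$, since $a(f)\in B$. By Hurwitz's theorem, for large $j$ the graph of $p_j$ meets it close to $g_0$ without being contained in it. Theorem \ref{thm:bbd} concludes.
\end{proof}

\subsection{Latt\`es maps}
A map $f$ is Latt\`es if a ramified Galois covering from a complex torus onto $\pk$ semi-conjugates an affine map to $f$ (see \cite{dupont}). Then $J^*(f)=\pk$. We lift to $V=\cc^k$. We get a map $\sigma:V\to\pk$, which is the quotient by a discrete affine group $\Gamma$, and an affine map $D$ with $\sigma\circ D=f\circ\sigma$. The translations in $\Gamma$ form a lattice $\La$, and the group $G\simeq\Gamma/\La$ of linear parts is finite.

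Since $\pk$ is smooth, the Chevalley--Shephard--Todd theorem shows that the stabilizer of any $y\in V$ is generated by complex reflections, and that near $y$
\begin{equation}\label{eq:chevalley}
\sigma(y+\zeta)=\chi(I(\zeta)).
\end{equation}
Here $I=(I_1,\dots,I_k)$ is a system of homogeneous basic invariants of the stabilizer, and $\chi$ is a local biholomorphism. Since $\pk$ is simply connected, $\Gamma$ is generated by its stabilizers, hence by reflections. Finally $G$ is irreducible, because the space of $G$-invariant constant $(1,1)$-forms is $H^{1,1}(\pk)$, which has dimension one.

A \emph{mirror} is the fixed hyperplane of a reflection of $\Gamma$. The \emph{order} $m(H)$ of a hyperplane $H$ is the order of its pointwise stabilizer in $\Gamma$, so $m(H)\geq2$ exactly for mirrors. There are finitely many mirrors modulo $\La$, and their union $\M$ is the critical set of $\sigma$. Any intersection of mirrors has compact image in $V/\La$.

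A \emph{lift of length} $\abs{T}=n$ is a map $T=D^n+\ell$ with $\ell\in\La$. It satisfies $\sigma\circ T=f^n\circ\sigma$, hence $T\Gamma T\inv\subset\Gamma$. It follows that lifts can be composed, that
$$m(TH)\geq m(H),\qquad T(\M)\subset\M,\qquad \pc(f)\subset\sigma(\M),$$
and that $\vec D$ normalizes $G$. By irreducibility, $\vec D$ is a similarity of ratio $\sqrt d$ for the $G$-invariant Hermitian metric, and \emph{some power of $\vec D$ is a scalar}.

A point or a subspace is \emph{periodic} if it is preserved by a lift of positive length. For any $y$, the points $T\inv y$ are dense in $V$, and so are the periodic points. Every intersection of mirrors is preperiodic, and if it is periodic then periodic points are dense in it. Every mirror is parallel to a periodic one.

\subsection{Perturbations in flat coordinates}
Let $v\in T_f\hd$. For a lift $T$ and $g$ close to $f$, put $\sigma_{T,g}=g^{\abs T}\circ\sigma\circ T\inv$, so that $\sigma_{T,f}=\sigma$. Define a vector field $W_T$ on $V$ by
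$$D\sigma\cdot W_T=\partial_v\sigma_{T,g}\vert_{g=f}.$$
It is meromorphic with poles in $\M$, invariant under $\vec T\La$, and linear in $v$. The chain rule gives
\begin{equation}\label{eq:chain}
W_{TS}=W_T+T_*W_S .
\end{equation}
If $v=X\circ f$ for a projective vector field $X$, then $W_T=\sigma^*X$ for every lift of length one.

Let $H$ be a mirror of order $m$, with affine equation $u$, and let $\nu$ be the vector orthogonal to $H$ with $du(\nu)=1$. Near a point of $H$ lying on no other mirror, $\sigma$ reads $(u,y')\mapsto(u^m,y')$, where $y'$ is the orthogonal projection to $H$. Therefore
\begin{equation}\label{eq:polar}
W_T=b\,u^{1-m}\nu+(\text{holomorphic}),\qquad\text{with $b$ holomorphic.}
\end{equation}
The \emph{leading coefficient} $a_T^H=(u^{m-1}du(W_T))\vert_H$ is a meromorphic function on $H$, with poles only on the other mirrors.

We say that $T$ is \emph{complete} for $H$ if $m(T\inv H)<m(H)$. By \eqref{eq:chain},
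\begin{equation}\label{eq:chain2}
a^H_{TS}=\begin{cases}a_T^H&\text{if $T$ is complete for $H$,}\\ a_T^H+a_S^{T\inv H}\circ T\inv&\text{otherwise,}\end{cases}
\end{equation}
where $T\inv H$ is given the equation $u\circ T$.

\section{Non-cancellation of the poles}\label{sec:poles}

From now until the end of \S\ref{sec:blender}, $f$ is a Latt\`es map and $k\geq2$. Each complete lift determines a piece of the post-critical set of $g$ close to $\sigma(H)$, and $a_T^H$ measures its first-order displacement. The next result says that these pieces can be made to move relative to one another, in a non-parallel way.

\begin{prop}\label{prop:poles}
Let $H$ be a periodic mirror. There are a projective vector field $X$ and two lifts $T,T'$, complete for $H$, such that $a_T^H-a_{T'}^H$ is non-constant for $v=X\circ f$.
\end{prop}

\begin{proof}
Suppose not. Let $\mathcal F$ be the set of mirrors of the form $T\inv H$ having the same order as $H$. By \eqref{eq:chain2}, our assumption passes from $H$ to every member of $\mathcal F$. Call $H'\in\mathcal F$ \emph{shallow} if some lift of length one is complete for $H'$, and \emph{deep} otherwise.

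Fix $H'\in\mathcal F$, with equation $u$. Let $S$ be a lift of length one such that $S\inv H'$ is a shallow member of $\mathcal F$. For $y\in H'$ on no other mirror, let $\Theta_S(y)$ be the linear form sending $X$ to the leading coefficient of $\sigma^*X$ at $S\inv y$, computed with the equation $u\circ S$. Viewing $X$ as a matrix, we have $\Theta_S(y)(X)=\eta(Xp)$. Here $p\in\cc^{k+1}$ represents $\sigma(S\inv y)$, and $\eta\neq0$ is an equation of the tangent hyperplane to $\sigma(S\inv H')$ at that point. We write $\Theta_S(y)=p\otimes\eta$.

Let $S'$ be another such lift. Completing $S$ and $S'$ by one more step and using \eqref{eq:chain2}, we find that
\begin{equation}\label{eq:const}
\Theta_S-\Theta_{S'}\text{ is constant on }H'.
\end{equation}
We also note that
\begin{equation}\label{eq:distinct}
\sigma(S\inv y)=\sigma(S'^{-1}y)\ \Longrightarrow\ S\inv y\equiv S'^{-1}y \mod\La .
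\end{equation}
Indeed, if $S'^{-1}y=\gamma S\inv y$ with $\gamma\in\Gamma$, then $S'\gamma S\inv\in\Gamma$ fixes $y$. As $H'$ and $S\inv H'$ have the same order, this element equals $S\gamma_0S\inv$ for some $\gamma_0\in\Gamma$ fixing $S\inv y$. Then $\gamma\gamma_0\inv$ is a translation of $\Gamma$ sending $S\inv y$ to $S'^{-1}y$.

\step{1}{if $H_1\in\mathcal F$ and there is $\tau\in\vec H_1\setminus\La$ with $\vec D\tau\in\La$, then $H_1$ is deep.}
Assume that $H_1$ is shallow. Take $S$ of length one, $H'=SH_1$ and $S'=S-\vec D\tau$. Since $H$ is periodic, $H'\in\mathcal F$. We have $\Theta_{S'}(y)=\Theta_S(y+\vec D\tau)$. A multiple of $\tau$ lies in $\La$, so $\Theta_S$ is invariant under a multiple of $\vec D\tau$, and the constant in \eqref{eq:const} vanishes. Since $p\otimes\eta$ determines the point $[p]$, this contradicts \eqref{eq:distinct}.

\step{2}{modulo $\La$, a generic point $y\in H'$ has at most $d^{k-1}$ preimages under $D$ on shallow members of $\mathcal F$.}
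Take two distinct such preimages $S\inv y$ and $S'^{-1}y$. By \eqref{eq:const}, the tensor $R=p\otimes\eta-p'\otimes\eta'$ does not depend on $y$, and by \eqref{eq:distinct}, $p$ and $p'$ are independent. If $\eta$ and $\eta'$ were independent, $R$ would have rank two, so $[p]$ and $[p']$ would stay on a fixed line as $y$ varies. Then $k=2$ and both $\eta$ and $\eta'$ would be equations of this line, which is absurd. Thus $\eta$ and $\eta'$ are proportional, and $R=p''\otimes\eta\neq0$. So the hyperplane $\{\eta=0\}$ does not depend on $y$, and it contains both $\sigma(S\inv H')$ and $\sigma(S'^{-1}H')$.

Consequently, if there are at least two preimages as in the statement, they project to distinct points of $f\inv(\sigma(y))$ lying in one hyperplane. B\'ezout's theorem gives the bound.

\step{3}{counting preimages.}
Let $N$ be such that $\vec D^N$ is a scalar. This scalar does not act injectively on the torus $\vec H/(\La\cap\vec H)$. Hence, among any $N$ consecutive directions $\vec D^{-j}\vec H$, there is one to which Step 1 applies. In particular there is a deep mirror.

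Let $y$ be a very general point on a deep mirror. Its $d^k$ preimages in $V/\La$ all lie on members of $\mathcal F$. By Step 2, at least $d^k-d^{k-1}\geq d^{k-1}$ of them lie on deep ones. We repeat this with these preimages. By Step 1, at least once every $N$ generations all the $d^k$ preimages lie on deep mirrors. So $y$ has at least $d^nd^{(k-1)nN}$ preimages under $D^{nN}$ lying in $\M/\La$. But these points are $cd^{-nN/2}$-separated, so $\M/\La$ contains at most $Cd^{(k-1)nN}$ of them. This is a contradiction for large $n$.
\end{proof}

We can now define $\mathcal Z$. For each direction $\alpha$ of mirrors, fix a periodic mirror $H_\alpha$ with this direction. Proposition \ref{prop:poles} gives lifts $T_\alpha,T'_\alpha$ complete for $H_\alpha$, and a periodic point $y_\alpha\in H_\alpha$ on no other mirror, such that the linear form
\begin{equation}\label{eq:formalpha}
v\longmapsto a^{H_\alpha}_{T_\alpha}(y_\alpha)-a^{H_\alpha}_{T'_\alpha}(y_\alpha)
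\end{equation}
does not vanish at some $v=X\circ f$.

Next let $m_*$ be the largest order of a mirror, and apply the proposition to a periodic mirror $H$ of order $m_*$. The resulting function $a=a^H_T-a^H_{T'}$ is non-constant and invariant under a lattice of $\vec H$. So it has a pole along the intersection of $H$ with another mirror. On this intersection choose a preperiodic point $y$ which is not an indeterminacy point of $a$. Choose a lift $S$ such that $y_*=Sy$ is periodic, and put $H_*=SH$, $T_*=ST$ and $T'_*=ST'$. By \eqref{eq:chain2}, for some $v=X\circ f$,
\begin{equation}\label{eq:blowup}
\big\vert a_{T_*}^{H_*}-a_{T'_*}^{H_*}\big\vert\to\infty\quad\text{at }y_* .
\end{equation}

Let $I$ and $\chi$ be as in \eqref{eq:chevalley} at $y_*$. Put $d_i=\deg I_i$ and $\delta_\rho(x)=(\rho^{d_i}x_i)_i$, so that $I(\rho\zeta)=\delta_\rho I(\zeta)$. For a holomorphic germ $F:(V,0)\to\cc^k$ we write $F=\sum_jF^{(j)}$, where the $i$-th component of $F^{(j)}$ is homogeneous of degree $d_i-j$. We call $F^{(j)}$ the part of \emph{defect} $j$. Thus $\delta_\rho\inv F(\rho\zeta)=\sum_j\rho^{-j}F^{(j)}(\zeta)$.

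\begin{lem}\label{lem:defect}
For $v$ as in \eqref{eq:blowup}, the holomorphic germ $F(\zeta)=DI(\zeta)\cdot(W_{T_*}-W_{T'_*})(y_*+\zeta)$ has a non-zero part of defect $j>m_*$.
\end{lem}

\begin{proof}
Let $R(\zeta)=(W_{T_*}-W_{T'_*})(y_*+\zeta)$. If the lemma fails, then
$$DI(\zeta)\cdot\rho^{m_*-1}R(\rho\zeta)=\rho^{m_*}\delta_\rho\inv F(\rho\zeta)$$
is bounded as $\rho\to0$. So the leading coefficient of the field $\rho^{m_*-1}R(\rho\,\cdot)$ at a generic $\zeta_0\in\vec H_*$ is bounded. This coefficient is $(a_{T_*}^{H_*}-a_{T'_*}^{H_*})(y_*+\rho\zeta_0)$, which contradicts \eqref{eq:blowup}.
\end{proof}

Each coefficient of $F^{(j)}$ is a linear form in $v$. We pick a non-zero one given by the lemma, and we let $\mathcal Z$ be the union of its kernel and of the kernels of the forms \eqref{eq:formalpha}. None of these hyperplanes contains all the vectors $X\circ f$.

\medskip

We end with some normalizations. We move the origin of $V$ to a periodic point outside $\M$. We fix $N$ such that $\vec D^N=\la\id$ is a scalar and each of $0$, $y_*$, $y_\alpha$ is fixed by a lift of length $N$. Put $q=\abs\la>1$. The lifts whose length is a multiple of $N$ are the maps $z\mapsto\la^nz+\ell$, $\ell\in\La$; we call them \emph{scalar}.

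By \eqref{eq:chain2}, composing a complete lift on the right does not change its leading coefficient. So, before defining $\mathcal Z$, we can arrange that $T_\alpha,T'_\alpha,T_*,T'_*$ are scalar, and that their inverses send the corresponding point $y_\alpha$ or $y_*$ outside $\M$.

\section{Curved leaves in the post-critical set}\label{sec:curved}

In this section and the next we fix $v\notin\mathcal Z$ and a sequence of maps
$$g=f+sv_s,\qquad s\to0^+,\quad v_s\to v .$$
Limits are taken along this sequence, from which we freely extract subsequences. A \emph{limit leaf} is a smooth piece of hypersurface in $V\setminus\M$ which is a $C^1$ limit of smooth hypersurfaces $\Sigma_g$ with $\sigma(\Sigma_g)\subset\pc(g)$.

\begin{prop}\label{prop:curved}
After extraction, there are an irreducible algebraic hypersurface $Z\subset V$ which is not an affine hyperplane, and a dense Zariski open subset $Z^\circ$ of its smooth part, with the following property. For every $\zeta\in Z^\circ$, some limit leaf has a tangent hyperplane parallel to $T_\zeta Z$.
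\end{prop}

\begin{proof}
We magnify the post-critical set near the fixed point $\sigma(y_*)$ of $f^N$. Note that $f^N\circ\chi=\chi\circ\delta_\la$.

\step{1}{a normal form.}
Say that a monomial $x^\beta$ in the $i$-th component of a self-map of $\cc^k$ has defect $d_i-\sum_j\beta_jd_j$. The polynomial maps $Y$ whose monomials have positive defect form a finite-dimensional space, on which $Y\mapsto\delta_\la\circ Y-Y\circ\delta_\la$ is invertible. By the implicit function theorem there is such a map $Y_g$, holomorphic in $g$ with $Y_f=0$, such that in the chart $\chi_g=\chi\circ(\id+Y_g)$ the map
$$G_g=\chi_g\inv\circ g^N\circ\chi_g=\delta_\la+O(s)$$
has no monomial of positive defect. Then on a fixed small polydisk $\Delta$ we have $\delta_{\la^j}\circ G_g\circ\delta_{\la^{-j-1}}=\id+O(s)$, uniformly in $j\geq0$. Composing these maps and shrinking $\Delta$, we get
\begin{equation}\label{eq:normal}
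G_g^p\circ\delta_{\la^{-p}}\longrightarrow\id\ \text{ on }\Delta,\qquad\text{whenever } p=p(g) \text{ satisfies } ps\to0 .
\end{equation}

\step{2}{rescaling.}
For $T\in\{T_*,T'_*\}$ let $P_g(\zeta)=\chi_g\inv\circ\sigma_{T,g}(y_*+\zeta)$. We have $P_f=I$, and $\partial_vP_g=DI\cdot W_T-(\partial_vY_g)\circ I$ at $g=f$. The last term does not depend on $T$. As $v\notin\mathcal Z$, we can thus choose $T$ so that $\Vert P_g^{(j_0)}\Vert\geq cs$ for some $j_0>m_*$. On the other hand $P_g-I=O(s)$. So $\rho_g=\max_{j\geq1}\Vert P_g^{(j)}\Vert^{1/j}$ tends to $0$ and satisfies $\rho_g\geq cs^{1/(m_*+1)}$.

Define $p=p(g)$ by $q^{-p-1}<\rho_g\leq q^{-p}$. Then $p\to\infty$ and $ps\to0$. After extraction,
$$\widetilde P_g(\zeta):=\delta_{\la^p}P_g(\la^{-p}\zeta)=\sum_j\la^{pj}P_g^{(j)}(\zeta)$$
converges locally uniformly on $V$ to a polynomial map $P\neq I$. The terms with $1\leq j\leq m_*$ are $O(s^{1-j/(m_*+1)})$, so they disappear in the limit. Thus
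$$P=I+P^{(j)}+P^{(j+1)}+\cdots,\qquad P^{(j)}\neq0,\quad j>m_* .$$
Like $I$, the map $P$ is proper. Its critical values form an algebraic hypersurface, whose preimage under $I$ we denote by $Z'$.

\step{3}{$Z'$ is not a union of affine hyperplanes.}
The rational vector field $(DI)\inv P^{(j)}$ is non-zero and homogeneous of degree $1-j<0$. So it has a pole along some mirror $H$ through $y_*$. Let $m\leq m_*$ be the order of $H$. Put
$$P_\rho(\zeta)=\delta_\rho P(\zeta/\rho)=I(\zeta)+\rho^jP^{(j)}(\zeta)+O(\rho^{j+1}).$$
Near a generic point $(0,y'_0)$ of $\vec H$, choose coordinates in the target for which $I$ reads $(u^m,y')$. After a change of the variable $y'$ in the source of size $O(\rho^j)$, the map $P_\rho$ reads $(\phi_\rho(u,y'),y')$, with
$$\phi_\rho=u^m+\rho^jb(u,y')+O(\rho^{j+1}).$$
Because of the pole, $b(\cdot,y'_0)$ vanishes to order at most $m-2$ at $u=0$.

Near $0$, the function $\phi_\rho(\cdot,y'_0)$ has $m$ zeros and $m-1$ critical points, and its critical values are $O(\rho^j)$. We claim that for small $\rho\neq0$ these values do not all vanish. Otherwise, along a sequence $\rho\to0$, there would be a single zero $u_\rho$, of multiplicity $m$. The equation $\partial_u^{m-1}\phi_\rho(u_\rho)=0$ gives $u_\rho=O(\rho^j)$. For $i\leq m-2$, dividing the equation $\partial_u^i\phi_\rho(u_\rho)=0$ by $\rho^j$ then yields $\partial_u^ib(0,y'_0)=0$ in the limit, a contradiction.

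The critical values of $P_\rho$ lift under $I$ to $\rho Z'$. So $Z'$ contains points $(u,y'_0/\rho)$ with $0<\abs u=O(\abs\rho^{j/m-1})$, and this tends to $0$ since $j>m$. As $y'_0$ is generic, this is impossible if $Z'$ is a finite union of hyperplanes. We let $Z$ be an irreducible component of $Z'$ which is not a hyperplane.

\step{4}{back to the post-critical set.}
Let $\chi_g^\flat$ be the Taylor polynomial of $\chi_g$ of order $\max d_i$, in an affine chart of $\pk$. Then $\psi_g=\delta_{\la^p}\circ\chi_g\inv\circ\chi^\flat_g\circ\delta_{\la^{-p}}$ tends to the identity locally uniformly on $\cc^k$. Let $Z_g$ be the preimage under $\chi_g^\flat\circ\delta_{\la^{-p}}$ of the set of critical values of $g^{\abs T}$. It is an algebraic hypersurface of bounded degree. After extraction, its normalized reduced equation converges to a non-zero polynomial, with zero set $Z_\infty$. Since $\sigma$ is locally invertible at $T\inv y_*$, the critical values of $\psi_g\inv\circ\widetilde P_g$ on a given compact set belong to $Z_g$. By Hurwitz's theorem, $Z_\infty\supset I(Z)$.

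Take a generic linear projection $\cc^k\to\cc^{k-1}$. The corresponding discriminants of the $Z_g$ are non-zero polynomials of bounded degree. After normalization and extraction, they also have a non-zero limit. It follows that near any point $x_0$ of a dense Zariski open subset of $Z_\infty$, the hypersurface $Z_g$ is a union of smooth graphs, which converge to $Z_\infty$ in the $C^1$ topology.

Let $Z^\circ$ be the set of smooth points $\zeta\in Z$, not critical for $I$, such that $x_0=I(\zeta)$ has this property. Given $\zeta\in Z^\circ$, fix a large integer $p_1$. The map
$$g^{N(p-p_1)}\circ\chi_g^\flat\circ\delta_{\la^{-p}}=\chi_g\circ G_g^{p-p_1}\circ\delta_{\la^{-p}}\circ\psi_g$$
sends $Z_g$ into $\pc(g)$. By \eqref{eq:normal}, it converges to $\chi\circ\delta_{\la^{-p_1}}$ near $x_0$. So the germ of $y_*+\la^{-p_1}Z$ at $y_*+\la^{-p_1}\zeta$ is a limit leaf.
\end{proof}

\section{Robust bifurcations from poles}\label{sec:blender}

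Fix a ball $\Omega\subset V$ centered at $0$, whose closure avoids $\M$ and has a neighborhood on which $\sigma$ is injective. Let $T$ be a scalar lift. For $g$ close to $f$, the map $g^{\abs T}$ reads $\Phi_{T,g}\circ T$ on $T\inv\Omega$, where
$$\Phi_{T,g}=\sigma\inv\circ\sigma_{T,g}=\id+sW_T+o(s)\quad\text{in }C^1(\overline\Omega).$$
So the drift of tangent directions is governed by $DW_T$. By \eqref{eq:chain}, it is additive:
\begin{equation}\label{eq:additive}
DW_{TS}(z)=DW_T(z)+DW_S(T\inv z).
\end{equation}
We first construct lifts with an exponentially large drift. We then show that they can be reached at a polynomial cost.

\subsection{Lifts with a large drift}

\begin{lem}\label{lem:kick}
Let $u$, $\nu$ and $m$ be the equation, the normal vector and the order of $H_\alpha$. There are finitely many sequences $(K_{i,J})_{J\geq1}$ of scalar lifts, of lengths $NJ+O(1)$, such that as $J\to\infty$ the point $K_{i,J}\inv(0)$ converges in $V\setminus\M$ and
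$$DW_{K_{i,J}}(z)=\la^{mJ}\big(c_i(z)\,\nu\otimes du+o(1)\big)\quad\text{uniformly on }\Omega .$$
The functions $c_i$ do not vanish on $\overline\Omega$, and for every angle $\theta$ there is $i$ such that $\abs{\arg c_i-\theta}<\pi/3$ on $\Omega$.
\end{lem}

\begin{proof}
Write $y=y_\alpha$, and let $S$ be the lift $y+\zeta\mapsto y+\la\zeta$. Since \eqref{eq:formalpha} does not vanish at $v$, we can choose $T\in\{T_\alpha,T'_\alpha\}$ such that
$$\kappa:=a_T(y)+\frac{a_S(y)}{\la^m-1}\neq0 .$$
By \eqref{eq:polar}, in a cone $\abs{du(\zeta)}\geq c\abs\zeta$ we have
$$DW_T(y+\zeta)=(1-m)\,a_T(y)\,du(\zeta)^{-m}\,\nu\otimes du+O(\abs\zeta^{1-m}),$$
and likewise for $S$. Let $E$ be a scalar lift such that $E\inv(\overline\Omega)$ is close to $y$ and disjoint from $H_\alpha$. Put $K_J=ES^JT$. For $z\in\Omega$ and $E\inv z=y+\zeta$, formula \eqref{eq:additive} gives
\begin{align*}
DW_{K_J}(z)&=DW_E(z)+\sum_{j=0}^{J-1}DW_S(y+\la^{-j}\zeta)+DW_T(y+\la^{-J}\zeta)\\
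&=\la^{mJ}(1-m)\,\kappa\,du(\zeta)^{-m}\,\nu\otimes du+O(q^{(m-1)J}).
\end{align*}
Also $K_J\inv(0)\to T\inv y\notin\M$. Finally, $E\inv(\overline\Omega)$ can be taken arbitrarily close to any given point. So finitely many choices of $E$ provide all the required arguments.
\end{proof}

\subsection{Reaching a small target}
Let $e_0$ be a normal vector to a mirror, and let $\gamma\in G$ be a corresponding reflection. The set $\La_0=\{t\in\cc:\ te_0\in\La\}$ is a lattice in $\cc$, because $(\id-\gamma)\La\subset\La\cap\cc e_0$. It satisfies $\la\La_0\subset\La_0$. Let $\mathcal E$ be the additive group generated by the orbit $Ge_0$. Then $\La_0e\subset\La$ for every $e\in\mathcal E$. Since $G$ is irreducible, $\mathcal E$ is Zariski dense in $V$.

\begin{lem}\label{lem:aim}
Let $e_1,e_2\in\mathcal E$ be parallel to no mirror, and let $n_0\geq0$. Let $z_*$ range in a compact subset of $V\setminus\M$, and $\xi$ in a bounded set of linear forms. If $n$ is large, $\xi(e_1)=1$, $\xi(e_2)=\la^{-n}$ and $\abs x\leq1$, then there is $\ell\in\La$ such that, with $L=2n+n_0$ and $z_j=\la^{-j}(z_*+\ell)$,
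\begin{enumerate}
\item[(i)] $\abs{z_L-xe_1}\leq Cq^{-n_0}$;
\item[(ii)] $\abs{\xi(z_L)-x}\leq Cq^{-L-n}$;
\item[(iii)] $\dist(z_j,\M)\geq cn^{-2}$ for $0\leq j\leq L$.
\end{enumerate}
The constants $c$ and $C$ do not depend on $n$ or $n_0$.
\end{lem}

\begin{proof}
Choose $b\in\La_0$ at bounded distance from $\la^n(\la^Lx-\xi(z_*))$. Write $b=\la^na_0+b_0$, with $a_0,b_0\in\La_0$ and $\abs{b_0}\leq Cq^n$. For $t\in\La_0$ with $\abs t\leq q^n$, let
$$\ell=(a_0+t)e_1+(b_0-\la^nt)e_2 .$$
Then $\xi(\ell)=\la^{-n}b$ and $\ell=\la^Lxe_1+O(q^{2n})$. So (i) and (ii) hold for all these $t$, and it remains to choose $t$ so that (iii) holds.

The mirrors of a given direction form a set $\{u\in\mathcal S\}$, where $u$ is a linear form and $\mathcal S\subset\cc$ is uniformly discrete and invariant under $u(\La)$. As a function of $t$,
$$u(z_j)=\text{const}+t\theta_j,\qquad\theta_j=\la^{-j}u(e_1)-\la^{n-j}u(e_2).$$
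If $j\leq n$, the second term contributes an element of $u(\La)$, so we may replace $\theta_j$ by $\la^{-j}u(e_1)$. If $j>n$, then $\abs{\theta_j}\asymp q^{n-j}$. In both cases $t\theta_j$ ranges over a grid of mesh $\asymp\abs{\theta_j}$ filling a disk of radius at least $cq^{-n_0}$.

Let $n_1$ be the least integer with $q^{n_1}\geq n$. For $j\in[n_1,n]\cup[n+n_1,L]$ the mesh is $O(1/n)$. So the proportion of those $t$ for which $u(z_j)$ is $1/n$-close to $\mathcal S$ is at most $C(n_0)n^{-2}$. There are $O(n)$ indices $j$ and finitely many directions. Hence for large $n$ some $t$ satisfies $\dist(z_j,\M)\geq c/n$ for all these $j$.

Since $\la\M\subset\M$, we have $\dist(z_{j+1},\M)\geq q\inv\dist(z_j,\M)$. Starting from $z_0$ or $z_n$, this gives (iii) for the remaining indices.
\end{proof}

We choose $e_1$ and $e_2$ according to the hypersurface $Z$ of Proposition \ref{prop:curved}. For $\zeta\in Z^\circ$, let $\xi_\zeta$ be the differential at $\zeta$ of a reduced equation of $Z$. The union of the hyperplanes $\ker\xi_\zeta$ is an irreducible constructible set containing two distinct hyperplanes, so it contains a dense Zariski open subset of $V$. Therefore we can find $e_2\in\mathcal E$, parallel to no mirror, such that the function $\zeta\mapsto\xi_\zeta(e_2)$ vanishes at some $\zeta_\infty\in Z^\circ$ but not identically.

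Pick $e_1\in\mathcal E$, parallel to no mirror, with $\xi_{\zeta_\infty}(e_1)\neq0$. Near $\zeta_\infty$, normalize $\xi_\zeta$ by $\xi_\zeta(e_1)=1$. By the open mapping theorem, $\xi_\zeta(e_2)$ takes the value $\la^{-n}$ close to $\zeta_\infty$ for every large $n$. We obtain linear forms $\xi_n\to\xi_\infty$ such that
\begin{equation}\label{eq:xin}
\xi_n(e_1)=1,\qquad\xi_n(e_2)=\la^{-n},\qquad\ker\xi_n\text{ is parallel to a tangent hyperplane of a limit leaf.}
\end{equation}

\subsection{The blender}
Given $\xi=\xi_n$, we write $z=xe_1+y$, with $x=\xi(z)$ and $y\in\ker\xi$. Let $B=\{\abs x<r,\ \abs y<r\}$, where $r<1$ is fixed so that $2B\subset\Omega$ for all large $n$. Let $\mathcal L_\e$ be the set of holomorphic graphs $x=\varphi(y)$ over $\{\abs y<r\}$ with $\abs{\varphi(0)}\leq r/2$ and $\sup\abs{D\varphi}\leq\e$.

\begin{prop}\label{prop:blender}
There are an arbitrarily large $n$, a number $\e>0$ and a finite set $\mathcal T$ of scalar lifts satisfying $T\inv\Omega\Subset B$, with the following property. If $g$ is far enough in the sequence, then for every $\Sigma\in\mathcal L_\e$ there is $T\in\mathcal T$ such that $\Phi_{T,g}(T\Sigma\cap\Omega)$ contains an element of $\mathcal L_\e$.
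\end{prop}

\begin{proof}
Let $u_\alpha$ and $\nu_\alpha$ be the equation and the normal vector of $H_\alpha$. We denote by $\langle\cdot,\cdot\rangle$ the Hermitian product on $(\ker\xi)^*$.

\step{1}{the available drifts span.}
Let $V'$ be the span of the $\nu_\alpha$ such that $\xi_\infty(\nu_\alpha)\neq0$. It is non-zero, since the $\nu_\alpha$ span $V$. Consider a reflection with normal $\nu_\alpha$. If $\xi_\infty(\nu_\alpha)\neq0$, it preserves $V'$ because $\nu_\alpha\in V'$. Otherwise it preserves $\xi_\infty$ and permutes the normal lines, so again it preserves $V'$. By irreducibility $V'=V$, and hence the forms $\xi_\infty(\nu_\alpha)du_\alpha$ span $V^*$.

By compactness we get $c_0\in(0,1)$ with the following property. For large $n$ and every unit vector $\omega\in(\ker\xi)^*$, there is $\alpha$ such that $\beta_\alpha=\xi(\nu_\alpha)du_\alpha\vert_{\ker\xi}$ satisfies
$$\abs{\beta_\alpha}\geq c_0\qquad\text{and}\qquad\abs{\langle\beta_\alpha,\omega\rangle}\geq4c_0\abs{\beta_\alpha}.$$

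\step{2}{choice of the lifts.}
We claim that for a suitable $n$, and for all $\abs{x_0}\leq r/2$ and all unit vectors $\omega$, there is a scalar lift $T$ of bounded length such that:
\begin{enumerate}
\item[(a)] $T\inv\Omega\subset\{\abs x<3r/4,\ \abs y<c_0r/8\}$;
\item[(b)] $T$ maps the hyperplane $\{x=x_0\}$ into $\{\abs x\leq r/4\}$;
\item[(c)] on $\Omega$, the form $\beta=\xi\circ DW_T\vert_{\ker\xi}$ satisfies $\abs\beta\geq1$ and $\re\langle\beta,\omega\rangle\leq-c_0\abs\beta$.
\end{enumerate}

Fix $n_0$ large, then $J$ much larger, and put $n=2J$. Take $\alpha$ as in Step 1. By Lemma \ref{lem:kick}, there is $K=K_{i,J}$ such that the argument of $\la^{mJ}c_i(z)\langle\beta_\alpha,\omega\rangle$ is within $\pi/3$ of $\pi$ for all $z\in\Omega$. Apply Lemma \ref{lem:aim} to $x_0$ and $z_*=K\inv(0)$. Put $A(z)=\la^Lz-\ell$ and $T=KA$. Then $T\inv(0)=z_L$, and $T$ has ratio $\la^{L+J+O(1)}$. Property (a) follows from (i). By (ii), $\abs x=O(q^{J-n})=O(q^{-J})$ on the image of $\{x=x_0\}$, which gives (b).

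For (c), we write $DW_T=DW_K+DW_A\circ K\inv$. Let $W$ be the vector field associated with the lift $z\mapsto\la z$. It is periodic and meromorphic, so $\abs{DW}\leq C\dist(\cdot,\M)^{-M}$ for some $M$. By \eqref{eq:additive},
$$DW_A(z)=\sum_{j=0}^{L-1}DW(\la^{-j}(z+\ell)).$$
The set $K\inv\Omega$ lies within $O(q^{-J})$ of $z_*$. Hence (iii) shows that $DW_A=O(n^{2M+1})$ on it, which is negligible compared to $q^{mJ}$. So $\beta=\la^{mJ}(c_i\beta_\alpha+o(1))$ as $J\to\infty$, and (c) follows.

We now fix $J$. The lifts just constructed have bounded length and satisfy (a), so they form a finite set $\mathcal T$.

\step{3}{the graph transform.}
Let $\e$ be small with respect to $\mathcal T$, and let $\Sigma=\{x=\varphi(y)\}\in\mathcal L_\e$. Choose $T$ as in Step 2, for $x_0=\varphi(0)$ and $\omega$ such that $D\varphi(0)=\abs{D\varphi(0)}\omega$. By (a) and (b), $T\Sigma$ contains a graph over $\{\abs y<2r\}$, of slope at most $\e$, on which $\abs x\leq r/3$. For small $s$, its image under $\Phi_{T,g}$ contains a graph $x=\widetilde\varphi(y)$ over $\{\abs y<r\}$ with $\abs{\widetilde\varphi(0)}\leq r/2$. At each point, the slope of this graph has the form
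$$D\widetilde\varphi=D\varphi(y')+s\beta(z)+O(s\e)+o(s),\qquad\abs{y'}<c_0r/8,\quad z\in\Omega .$$
The error terms are uniform in $\Sigma$, and the constant in $O(s\e)$ depends only on $\mathcal T$. By the Schwarz lemma, $\abs{D\varphi(y')-D\varphi(0)}\leq c_0\e/4$.

If $\abs{D\varphi(0)}\leq\e/2$, we get $\abs{D\widetilde\varphi}\leq3\e/4+O(s)\leq\e$. Otherwise (c) gives $\re\langle\beta(z),D\varphi(y')\rangle\leq-c_0\e\abs{\beta(z)}/4$. Then $\abs{D\varphi(y')+s\beta(z)}^2\leq\e^2-sc_0\e/2+O(s^2)$, whence
$$\abs{D\widetilde\varphi}\leq\e-sc_0/4+O(s\e)+o(s)\leq\e .$$
In both cases the new graph belongs to $\mathcal L_\e$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
To prove the first assertion, it is enough to show that every sequence $g=f+sv_s$ as in \S\ref{sec:curved} has terms in $\bif$. Extract a subsequence as in Proposition \ref{prop:curved}, and take $n$, $\e$ and $\mathcal T$ as in Proposition \ref{prop:blender}.

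By \eqref{eq:xin}, there is a limit leaf $\Sigma$ whose tangent hyperplane at some point $z_1$ is parallel to $\ker\xi$. The group $\xi(\La)$ contains $\la^{-n}\La_0$, which is $r/4$-dense in $\cc$ for large $n$. So there are $\ell_j\in\La$ such that the points $\la^jz_1-\ell_j$ are bounded and satisfy $\abs x\leq r/4$. As $j\to\infty$, the part of $\la^j\Sigma-\ell_j$ coming from a small neighborhood of $z_1$ becomes $C^1$-close on $\Omega$ to a hyperplane $\{x=\text{const}\}$. Fix a large $j$ and apply $g^{Nj}$ to the hypersurfaces approximating $\Sigma$. For $g$ far enough in the sequence, we obtain $\Sigma_0\in\mathcal L_\e$ with $\sigma(\Sigma_0)\subset\pc(g)$.

For $g$ in a connected neighborhood $U$ of $f$ and $T\in\mathcal T$, the map $h_{T,g}=T\inv\circ\Phi_{T,g}\inv$ sends $B$ into $T\inv\Omega\Subset B$. In the chart $\sigma$ it is an inverse branch of $g^{\abs T}$. Proposition \ref{prop:blender} provides inductively $\Sigma_j\in\mathcal L_\e$ and $T_j\in\mathcal T$ such that $h_{T_j,g}(\Sigma_j)\subset\Sigma_{j-1}$. So $\Sigma_0$ contains the point of the limit set with itinerary $(T_j)$.

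Now $\sigma(B)$ is disjoint from $\pc(f)$. Since $J^*(f)=\pk$, it meets $J^*(g)$ for all $g\in U$ if $U$ is small. Lemma \ref{lem:criterion} shows that $g\in\bif$.

\medskip

The sets $\{f+sv':\ v'\in\mathcal O,\ 0<s<s_0\}$ are open, so they lie in the interior of $\bif$. By compactness, $s_0$ can be chosen uniformly when $v$ ranges in a compact subset of the complement of $\mathcal Z$. As $\mathcal Z$ has measure zero, $f$ is a density point of the interior of $\bif$. For the last assertion, take $X$ such that $X\circ f\notin\mathcal Z$, and apply this uniformity to the circle of vectors $e^{i\theta}X\circ f$.
\end{proof}

\section{Density of stability from domination}\label{sec:thin}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Write $z\in\cc^k$ as $(x,z')$, with $x=z_1$, and put $M=d^k$. Define $P=(P_1,P')$, where $P'=(P_2,\dots,P_k)$, by
$$P_1=z_k^d-Mz_1+M-1,\qquad P_i=z_{i-1}^d-z_i\quad(2\leq i\leq k).$$
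The terms of degree $d$ have no common zero except the origin. So the maps
$$f_t=(R_1P_1+t,\ R_2P'),\qquad R_1,R_2>0,$$
belong to $\hd(\pk)$. We will take $1\ll R_1\ll R_2$.

\step{1}{the geometry of $f_t$.}
The pair $(x,P')$ is a global system of coordinates. On the curve $\mathcal C=\{P'=0\}$ we have $P_1=x^M-Mx+M-1$. This polynomial has a double root at $1$, and $M-2\geq2$ other roots, all simple. So $P$ has $M-1$ zeros $a_1,a_2,\dots$, with distinct first coordinates. Only $a_1=(1,\dots,1)$ is critical. The Jacobian of $P$ has a simple zero along $\mathcal C$ at $a_1$, so $\crit(P)$ is smooth and transverse to $\mathcal C$ there.

Choose $r$ so that the $a_i$ lie in $\{\abs x<r/2,\ \abs{z'}<r\}$, and let $\mathbb B=\{\abs x<r,\ \abs{z'}<r\}$. Call a pair of points \emph{steep} if their difference lies in the cone $\{\abs x\leq\kappa\abs{z'}\}$. Here $\kappa<1/8$ is so small that the first coordinates of the $a_i$ are $4\kappa r$-separated, and that the cone contains no tangent line to $\mathcal C$ at a point $a_i$.

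Take small balls $B_i\Subset\{\abs x<r/2,\ \abs{z'}<r\}$ centered at the $a_i$. Then a steep pair in $\bigcup B_i$ lies in a single ball, and $\crit(P)$ avoids $\overline B_i$ for $i\geq2$. Moreover, the kernel of $DP'$ is tangent to $\mathcal C$. So $\abs{P'(a)-P'(b)}\geq c\abs{a-b}$ whenever $a,b\in B_i$ form a steep pair or are both critical.

If $R_1$ and $R_2/R_1$ are large, it follows that for $\abs t\leq2r$ the map $g=f_t$ satisfies:
\begin{enumerate}
\item[(D1)] $g\inv(\overline{\mathbb B})\subset\bigcup B_i$, and $\crit(g)$ avoids $\overline B_i$ for $i\geq2$;
\item[(D2)] if $a,b\in B_i$ form a steep pair or are both critical, then $g(a),g(b)$ form a steep pair, and $\abs{g(a)'-g(b)'}\geq2\abs{a-b}$.
\end{enumerate}
The estimates behind (D2) hold with room to spare, and only involve the first derivatives of $g$ and of its Jacobian on the convex sets $\overline B_i$. So (D1) and (D2) hold on a neighborhood $U$ of $\{f_t:\abs t\leq2r\}$ in $\hd(\pk)$.

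For $g\in U$, the set $K(g)=\bigcap_ng^{-n}(\mathbb B)$ is compact. By (D1) it contains $J^*(g)$. Let $U_0$ be the set of $g\in U$ such that $K(g)\cap\crit(g)=\emptyset$. It is open, and it contains no Misiurewicz parameter since $J^*$ is totally invariant. Thus $U_0\cap\bif=\emptyset$.

\step{2}{there is at most one active critical point.}
For $n\geq1$, let $C_n(g)=\crit(g)\cap g^{-n}(\mathbb B)$. If $a,b\in C_n(g)$, then by induction $g^n(a),g^n(b)$ form a steep pair, and
\begin{equation}\label{eq:expansion}
\abs{g^n(a)'-g^n(b)'}\geq2^n\abs{a-b}.
\end{equation}
So $C_n(g)$ has diameter at most $2^{1-n}r$, and $K(g)$ contains at most one critical point.

Let $U'\subset U\setminus U_0$ be a ball. For $g\in U'$, let $c(g)$ be the unique critical point in $K(g)$. We claim that $c$ is holomorphic. Consider the map
$$\Pi:(g,a)\longmapsto(g,g^n(a)'),\quad\text{from}\quad\bigcup_{g\in U'}\{g\}\times C_n(g)\quad\text{to}\quad U'\times\{\abs{z'}<r\}.$$
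Its source is an open subset of a hypersurface, and has the same dimension as its target. It is injective by \eqref{eq:expansion}. Since $g^n(a)$ and $g^n(c(g))\in\bigcup B_i$ form a steep pair, the first coordinate of $g^n(a)$ has modulus at most $3r/4$. Hence $\Pi$ is proper, and therefore a biholomorphism. The second component of $\Pi\inv(g,0)$ is holomorphic in $g$ and $2^{1-n}r$-close to $c(g)$. This proves the claim.

\step{3}{$\bif\cap\,U$ is nowhere dense.}
Let $U'$ be as above. Suppose that some $g_0\in U'$ has a critical point which is mapped by $g_0^n$ to a repelling periodic point $p(g_0)\in J^*(g_0)$, of period $\ell$. This critical point lies in $K(g_0)$, so it is $c(g_0)$. The maps $g\mapsto g^{n+j\ell}(c(g))$, $j\geq0$, are holomorphic and bounded, hence equicontinuous. So for $g$ near $g_0$, the orbit of $g^n(c(g))$ under $g^\ell$ stays in a small neighborhood of the repelling point $p(g)$. This forces $g^n(c(g))=p(g)$.

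Thus $U'$ contains no Misiurewicz parameter, and it is disjoint from $\bif$. We conclude that $\bif\cap\,U$ is contained in the boundary of the open set $U_0$.

\step{4}{$\bif\cap\,U$ is non-empty.}
Since $a_2$ is a simple zero of $P$, the map $f_t$ has an inverse branch $\mathbb B\to B_2$. Its fixed point $p(t)=(x(t),p'(t))$ is repelling for $f_t$ and holomorphic in $t$. It belongs to $J^*$, and so does its continuation to nearby maps.

The restriction of $P'$ to $\crit(P)\cap B_1$ is a biholomorphism onto a neighborhood of $0$. So there is a unique critical point $a(t)\in B_1$ with $R_2P'(a(t))=p'(t)$. It is holomorphic in $t$, and $a(t)=a_1+O(1/R_2)$. Now $p(t)$ is a critical value of $f_t$ if and only if
$$t+R_1P_1(a(t))-x(t)=0 .$$
We have $\abs{x(t)}<r/2$ and $R_1P_1(a(t))=O(R_1/R_2)$. By Rouch\'e's theorem this equation has exactly one solution $t_0$ in $\{\abs t\leq2r\}$. Hence $f_{t_0}$ is a Misiurewicz parameter.
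\end{proof}

\section{Further considerations and open problems}\label{sec:further}

The Main Theorem says nothing about perturbations tangent to $\mathcal Z$. In particular, we do not know whether Latt\`es maps are \emph{interior} points of $\bif$. A new argument would be needed near symmetric products of rational maps. For these the post-critical set remains a union of hyperplanes and of the discriminant, so it provides no curved leaf as in Proposition \ref{prop:curved}.

\medskip

For the maps of \S\ref{sec:thin}, property (D2) shows that $K(g)$ contains no steep pair of distinct points. So $J^*$ is a Lipschitz graph over a subset of the plane, and its Hausdorff dimension is at most $2$. Theorem \ref{thm:thin} is therefore consistent with the heuristic of \cite{dujardin} that repellers of dimension larger than $2$ should create large sets of bifurcations. It suggests the following corrected form of the third problem: if $g\in\bif$ and $J^*(g)$ contains a hyperbolic repeller of dimension larger than $2$, does $g$ belong to the closure of the interior of $\bif$?

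\end{document}
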